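\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{cite,amsmath,amssymb,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}
\title{Nearly Tight Lower Bounds for Unconditionally Secure Broadcast Encryption}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Subscription services use broadcast encryption to reach a changing set of users over a channel that everyone can hear. Each of $n$ users stores a key, and a later broadcast must be readable by the chosen users and hidden from the coalition of all the others. The known unconditionally secure schemes have either a broadcast of nearly linear length or keys of superpolynomial size. This tradeoff was known to be necessary only for restricted encodings, or for broadcasts with no overhead. We prove it for arbitrary schemes. With an $\ell$-bit broadcast, the average key has $2^{\Omega(\sqrt{n/\ell})}$ bits, even for a one-bit message with constant decoding and secrecy errors. Hence keys of polynomial size force a broadcast of $\Omega(n/\log^2 n)$ bits, while $O(n/\log n)$ bits suffice. The proof labels a tree with mutual information terms that add up to the entropy of one key, and reuses the same users in all subtrees of a level. For messages of any length, we show that a broadcast $n^{o(1)}$ times as long as the message requires keys superpolynomially longer than the message. For linear schemes we determine the exponent of the key size up to a constant factor.
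\end{abstract}

\section{Introduction}
A content provider that transmits over a shared link must be able to exclude users whose subscriptions have ended or whose devices have been compromised. Encrypting separately for each remaining user achieves this, but the transmission then grows with the audience. Broadcast encryption \cite{Berkovits,FiatNaor} aims to shorten the transmission by storing correlated keys in the devices. It operates in two phases.
\begin{itemize}
\item {\it Key placement:} Each of the $n$ users receives a private key. The set of users who will be revoked is not yet known.
\item {\it Broadcast:} The revoked set is announced and the server sends one signal. Every other user recovers the message from the signal and its own key. The revoked users learn nothing, even if they pool their keys.
\end{itemize}
Under computational assumptions on bilinear groups, both the signal and the private keys can be very short \cite{BGW}. With unconditional security, the standard method divides the users into groups and stores a one-time pad for every subset of every group. To send one bit with an $\ell$-bit signal, it uses keys of about $2^{n/\ell}$ bits. The tradeoff between these two costs has been studied since the 1990s \cite{BlundoCresti,BMS,LubyStaddon,KYDB}. The known exponential lower bounds assume either that the signal is as short as the message, or that it has a prescribed combinatorial form. They leave open whether a general code can combine keys of polynomial size with a signal of, say, polylogarithmic length.

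We show that it cannot. With keys of polynomial size, the grouping method is optimal for one-bit messages to within a factor $O(\log n)$. Our starting point is the method of Ghasemi and Ramamoorthy \cite{GR} for coded caching. They arrange entropy inequalities on a labeled tree, and let sibling subtrees reuse the same files, so that one file contributes to the bound many times. In our tree the sibling subtrees reuse the same users, and the secrecy of one message bit contributes at exponentially many leaves.

Section \ref{sec:background} gives the model, the earlier work and our results. The main bound is proved in Section \ref{sec:lower}, and Section \ref{sec:gap} measures its distance from the known constructions. Section \ref{sec:variants} treats long messages, linear schemes and ideal hash functions. Section \ref{sec:comparison} compares our bounds with earlier ones, and Section \ref{sec:conclusions} lists what remains open.

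\section{Background, Related Work and Summary of Contributions}
\label{sec:background}
All random variables take finitely many values, $\log$ is to base two, and $[n]=\{1,\dots,n\}$. For $A\subseteq[n]$ we write $Z_A=(Z_j)_{j\in A}$. A one-time broadcast encryption scheme for $n$ users and at most $r$ revocations has three parts.
\begin{itemize}
\item A distribution $p$ for the keys $Z=(Z_1,\dots,Z_n)$. The message $W$ is uniform on $\{0,1\}^F$ and independent of $Z$.
\item For each $R\subseteq[n]$ with $|R|\le r$, an encoder, which is a conditional distribution of the signal $X_R\in\{0,1\}^\ell$ given $(Z,W)$. Any private data of the server is absorbed into this distribution.
\item For each such $R$ and each $j\notin R$, a decoding function $\mu_{j,R}(Z_j,X_R)$.
\end{itemize}
The decoders are told $R$ free of charge, so $\ell$ does not include a description of $R$. The {\it key size} is $k=\frac1n\sum_{j} H(Z_j)$. It is at most the length of the longest key in bits.

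\begin{definition}
A scheme is {\it perfect} if, for every $R$, each decoder outputs $W$ with probability one and $I(W;X_R,Z_R)=0$. A scheme with $F=1$ has {\it margin} $\gamma>0$ if there is a number $\theta$ such that, for every $R$,
\begin{align}
\Pr[\mu_{j,R}(Z_j,X_R)=W]&\ge\theta+\gamma &&\text{for all } j\notin R, \label{eq:correct}\\
\Pr[g(Z_R,X_R)=W]&\le\theta &&\text{for all functions } g. \label{eq:secret}
\end{align}
\end{definition}
By averaging, (\ref{eq:secret}) also holds for randomized $g$. Since $\theta\ge1/2$, we have $\gamma\le1/2$. Any perfect scheme gives a one-bit scheme of margin $1/2$ with the same $k$ and $\ell$: regard all message bits but the first as randomness of the server.

\subsection{Related work}
Fiat and Naor \cite{FiatNaor} gave a perfect scheme with $\ell=F$, whose keys have $2^{n-1}F$ bits when $r=n$. This is optimal for $\ell=F$, by results of Blundo and Cresti \cite{BlundoCresti} and Kurosawa et al.\ \cite{KYDB}. Blundo, Frota Mattos and Stinson \cite{BMS} began the study of the tradeoff for longer signals. Further constructions appear in \cite{Stinson,PGMM,WS}. To our knowledge, no superpolynomial lower bound on the key size of unrestricted schemes was known even for $\ell=2F$.

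Luby and Staddon \cite{LubyStaddon} proved strong tradeoffs in a combinatorial model, where users hold subsets of a pool of independent keys and each transmission is opened by designated combinations of them. Subset-cover schemes, in which the message is encrypted once for each set in a cover of the audience, are studied further in \cite{NNL,GRW,AK}. These bounds do not apply to arbitrarily correlated keys or to arbitrary encoders.

Such restrictions can change the answer. If secrecy is required only against each revoked user separately, the problem becomes conditional disclosure of secrets for the index predicate. There, linear decoding forces the key and the signal to have total length $\Omega(\sqrt n)$ \cite{GKW}, but a nonlinear scheme achieves $n^{o(1)}$ \cite{LVW}. Entropy arguments do cover nonlinear schemes, although they often give small bounds. In secret sharing, for instance, the Shannon inequalities on the shares and the secret yield at most a linear bound per share \cite{Csirmaz}, a limit attained in \cite{Williamson}.

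Besides the tree method of \cite{GR}, our main proof borrows three tools. Conditionally independent copies of random variables were used by Zhang and Yeung \cite{ZY} to derive non-Shannon inequalities. An attacker who samples an honest party's secret from its posterior distribution is familiar from Impagliazzo and Rudich \cite{IR}. The decomposition of a reversible chain into a forward and a backward martingale is due to Lyons and Zheng \cite{LZ}; we use it in the manner of Naor, Peres, Schramm and Sheffield \cite{NPSS}.

\subsection{Summary of our contributions}
\begin{itemize}
\item Every scheme of constant margin has key size $2^{\Omega(\sqrt{r/\ell})}$ as $r/\ell\to\infty$ (Theorem \ref{thm:main}). Equivalently, revoking $r$ users costs $\Omega(r/\log^2k)$ bits of transmission. Nothing is assumed about the structure of the keys, the encoders or the decoders.
\item For one-bit messages and arbitrary revoked sets, this determines the optimal signal length to within a factor $O(\log k)$ (Theorem \ref{thm:gap}).
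\item For perfect schemes with $r=n$ and messages of any length, $\ell/F=n^{o(1)}$ implies $k/F=n^{\omega(1)}$ (Theorem \ref{thm:long}).
\item For linear schemes with $r=n$, the exponent of the grouping method is optimal up to a constant factor at every message length (Theorem \ref{thm:linear}).
\end{itemize}

\section{Lower Bound on the Key Size}
\label{sec:lower}
A small case with a known answer shows how users can be reused.
\begin{example}
\label{ex:three}
Let $n=3$. Suppose that each set $S$ containing user $1$ has a uniform pad bit $B_S$, which is a function of $Z_j$ for each $j\in S$ and is independent of $Z_{[3]\setminus S}$. Draw a second key vector $Z'$ by keeping $Z_2'=Z_2$ and sampling the other two keys afresh from their distribution given $Z_2$. Then
\begin{align*}
H(Z_1)&=H(Z_1|Z_2)+I(Z_1;Z_2)\\
&\stackrel{(a)}{=}H(Z_1|Z_2)+I(Z_1;Z')\\
&\stackrel{(b)}{=}H(Z_1|Z_2,Z_3)+I(Z_1;Z_3|Z_2)+I(Z_1;Z'|Z_3')+I(Z_1;Z_3')\\
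&\stackrel{(c)}{\ge}4.
\end{align*}
Here (a) holds because $Z'$ is independent of $Z_1$ given $Z_2$, and (b) applies the chain rule to both terms. For (c), the four terms are at least the entropies of $B_{\{1\}}$, $B_{\{1,3\}}$, $B_{\{1,2\}}$ and $B_{\{1,2,3\}}$, in that order. The last two pads have the same values under $Z$ and $Z'$, because $Z_2$ determines them.
\end{example}

In step (b), user $3$ is used in both branches. Each further user would double the number of terms again. The difficulty is step (c). Once the signal is longer than the message, the users need not share any pad, and resampling may destroy their ability to decode. We will show that it does little damage if the keys of a large random block of users are kept.

\begin{definition} {\it Refresh.}
Let $A\subseteq[n]$. To refresh a key vector $z$ over $A$ is to draw, with new randomness, a vector $z'$ from $p$ conditioned on $z'_A=z_A$.
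\end{definition}
If $Z$ has distribution $p$, then so does its refresh.

\begin{definition} {\it Problem instance.}
A {\it block} is a sequence of $a$ users, with repetitions allowed. In unions, a block stands for the set of its entries. A problem instance is a list of blocks $P_1,\dots,P_d$ with $da\le r$. Its tree is the complete binary tree of depth $d$, whose nodes are the binary strings of length at most $d$.
\end{definition}

Algorithm \ref{alg:label} assigns to each node $b$ a label $y_j(b)$ for each user $j$. On the way from the root to $b$, the block of each level is either revoked or used for a refresh. All nodes of one level use the same block.

\begin{algorithm}[t]
\caption{Labeling a node}\label{alg:label}
\begin{algorithmic}[1]
\Require Blocks $P_1,\dots,P_d$ and a node $b=b_1\cdots b_t$.
\State Draw $Z^0$ from $p$ and set $R_0=\emptyset$.
\For{$i=1,\dots,t$}
\If{$b_i=0$} \Comment{revoke the block}
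\State Set $R_i=R_{i-1}\cup P_i$ and $Z^i=Z^{i-1}$.
\Else \Comment{refresh over the block}
\State Set $R_i=R_{i-1}$, and let $Z^i$ be a refresh of $Z^{i-1}$ over $R_{i-1}\cup P_i$.
\EndIf
\EndFor
\Ensure $y_j(b)=I(Z_j^0;Z^t\,|\,Z^t_{R_t})$ for $j\in[n]$, evaluated for the joint distribution defined above.
\end{algorithmic}
\end{algorithm}

\begin{claim}
\label{clm:sum}
For every problem instance and every user $j$, we have $\sum_{b\in\{0,1\}^d}y_j(b)=H(Z_j)$.
\end{claim}
\begin{IEEEproof}
The root has label $I(Z_j^0;Z^0)=H(Z_j)$. Take a node $b$ of depth $t<d$, and put $R=R_t$ and $A=R\cup P_{t+1}$. The chain rule gives
\[
y_j(b)=I(Z_j^0;Z^t|Z^t_A)+I(Z_j^0;Z^t_A|Z^t_R).
\]
The first term is $y_j(b0)$. At the child $b1$ we have $Z^{t+1}_A=Z^t_A$, and $Z^{t+1}$ is independent of $Z_j^0$ given $Z^t_A$. Hence $y_j(b1)=I(Z_j^0;Z^{t+1}|Z^{t+1}_R)$ equals the second term. Every internal label is therefore the sum of the labels of its two children.
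\end{IEEEproof}

Now fix a leaf $b$, and write $R=R_d$. Since $|R|\le da\le r$, the scheme has an encoder for $R$. We treat $Z^d$ as the true keys: we draw an independent message bit $W$, and generate $X_R$ from $(Z^d,W)$ with new randomness. For $j\in R$ we let $\mu_{j,R}$ be the constant $0$. The next claim says that if the label is small, the revoked users can forge the old key $Z_j^0$.

\begin{claim}
\label{clm:forge}
If (\ref{eq:secret}) holds, then for every problem instance, leaf $b$ and user $j$,
\[
\Pr[\mu_{j,R}(Z_j^0,X_R)=W]\le\theta+\sqrt{y_j(b)/2}.
\]
\end{claim}
\begin{IEEEproof}
Using only $Z^d_R$ and new randomness, draw $Y$ from the conditional distribution of $Z_j^0$ given $Z^d_R$. Then $\mu_{j,R}(Y,X_R)$ is a randomized function of $(Z^d_R,X_R)$. As $Z^d$ has distribution $p$, this function equals $W$ with probability at most $\theta$.

The relative entropy of the law of $(Z_j^0,Z^d)$ with respect to the law of $(Y,Z^d)$ is $I(Z_j^0;Z^d|Z^d_R)=y_j(b)$. By Pinsker's inequality, their total variation distance is at most $\sqrt{y_j(b)\ln2/2}\le\sqrt{y_j(b)/2}$. In both cases $(W,X_R)$ is generated from $Z^d$ by the same channel, so appending it does not increase this distance.
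\end{IEEEproof}

It remains to show that the old keys still decode. For a pair $u=(x,w)\in\{0,1\}^\ell\times\{0,1\}$ and a key vector $z$, define the {\it score}
\[
\sigma_u(z)=\frac1n\,\big|\{j\in[n]:\mu_{j,R}(z_j,x)=w\}\big|.
\]
There are only $2^{\ell+1}$ scores, so a random block of size well above $\ell$ estimates all of them. A refresh leaves these estimates unchanged. The following lemma, proved in Appendix \ref{app:drift}, bounds the total change along a path.

\begin{lemma}
\label{lem:drift}
Let $P_1,\dots,P_d$ be independent and uniform in $[n]^a$, with $da\le r$. For every leaf $b$,
\[
\Ex\max_u\big(\sigma_u(Z^d)-\sigma_u(Z^0)\big)\le\sqrt{\frac{2d(\ell+1)\ln2}{a}},
\]
where the expectation is over the blocks and the key vectors.
\end{lemma}

We can now prove our main result.
\begin{theorem}
\label{thm:main}
Consider a scheme for $n$ users and at most $r$ revocations, with margin $\gamma$ and signal length $\ell$. Let $r_0=\min(r,\gamma n/4)$. Then its key size satisfies
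\[
k\ge\frac{\gamma^2}{8}\,2^{d},\qquad\text{where}\quad d=\left\lfloor\gamma\sqrt{\frac{r_0}{6(\ell+1)}}\right\rfloor .
\]
\end{theorem}
\begin{IEEEproof}
If $d=0$, the tree is a single leaf with $R=\emptyset$. Then Claim \ref{clm:forge} and (\ref{eq:correct}) give $H(Z_j)\ge2\gamma^2$ for all $j$. So let $d\ge1$, and put $s=d(\ell+1)/\gamma^2\ge4$ and $a=\lfloor6s\rfloor$. We have
\begin{equation}
da\le6d^2(\ell+1)/\gamma^2\le r_0\qquad\text{and}\qquad a\ge5.75\,s\ge(8\ln2)\,s. \label{eq:params}
\end{equation}
Choose the $d$ blocks independently and uniformly from $[n]^a$. Fix a leaf $b$ and let $U=(X_R,W)$. For every choice of blocks we have $|R|\le\gamma n/4$. By (\ref{eq:correct}) and $\theta+\gamma\le1$,
\[
\Ex\,\sigma_U(Z^d)\ge(1-\gamma/4)(\theta+\gamma)\ge\theta+3\gamma/4 .
\]
By (\ref{eq:params}), the bound of Lemma \ref{lem:drift} is at most $\gamma/2$. That bound concerns the maximum over $u$, so it applies to $U$ although $U$ depends on $Z^d$. Hence
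\[
\Ex\,\sigma_U(Z^0)\ge\theta+\gamma/4 .
\]
Let $\bar y(b)$ be the mean of $y_j(b)$ over the blocks and a uniform user $j$. Averaging Claim \ref{clm:forge} and using the concavity of the square root, we obtain
\[
\Ex\,\sigma_U(Z^0)\le\theta+\sqrt{\bar y(b)/2}.
\]
Thus $\bar y(b)\ge\gamma^2/8$ for each of the $2^d$ leaves. By Claim \ref{clm:sum}, $k=\sum_b\bar y(b)\ge2^d\gamma^2/8$.
\end{IEEEproof}

\begin{corollary}
\label{cor:length}
Under the hypotheses of Theorem \ref{thm:main},
\[
\ell+1\ge\frac{\gamma^2r_0}{6\log^2(16k/\gamma^2)} .
\]
\end{corollary}
\begin{IEEEproof}
The theorem gives $\gamma\sqrt{r_0/(6(\ell+1))}\le d+1\le\log(16k/\gamma^2)$. Square and rearrange.
\end{IEEEproof}

\section{Multiplicative Gap Between Upper and Lower Bounds}
\label{sec:gap}
Let $\ell^\star(n,k)$ be the least signal length of a perfect scheme with $F=1$, $r=n$ and key size at most $k$.
\begin{theorem}
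\label{thm:gap}
For all $n$ and all $k\ge2$,
\[
\max\left(1,\ \frac{n}{384(\log k+6)^2}\right)\le\ell^\star(n,k)\le\left\lceil\frac{n}{\log k}\right\rceil .
\]
The ratio of the two bounds is $O(\log k)$.
\end{theorem}
\begin{IEEEproof}
The message is independent of the keys, so $\ell\ge1$. Corollary \ref{cor:length} with $\gamma=1/2$ and $r_0=n/8$ gives $2\ell\ge\ell+1\ge n/(192(\log k+6)^2)$.

The upper bound is the standard grouping construction. Divide the users into $\lceil n/g\rceil$ groups of size at most $g=\lfloor\log k\rfloor+1$. For each nonempty subset of each group, give an independent uniform bit to the members of that subset. Each user holds at most $2^{g-1}\le k$ bits. For each group $G$, the server sends $W$ plus the bit of $G\setminus R$ modulo two, or $0$ if $G\subseteq R$. Every remaining user can remove the pad of its group, and no revoked user holds any of the pads in use.
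\end{IEEEproof}

In particular, for $k=n^{\Theta(1)}$ the optimum lies between $\Omega(n/\log^2n)$ and $O(n/\log n)$. A signal of $n^{1-\varepsilon}$ bits requires keys of $2^{\Omega(n^{\varepsilon/2})}$ bits.

The bound is also nearly tight for fewer revocations. The polynomial interpolation scheme of \cite{NaorPinkas} revokes $r$ users with keys of $O(\log n)$ bits and a signal of $O(r\log n)$ bits. By Corollary \ref{cor:length}, every scheme of constant margin with keys of polynomial size needs $\Omega(r/\log^2n)$ bits.

\section{Lower Bounds for Variants of the Problem}
\label{sec:variants}
\subsection{Long messages}
Theorem \ref{thm:main} measures the signal in bits, and says little once $F\ge n$. For such messages the natural costs are the ratios $\ell/F$ and $k/F$. We bound them with a second tree, which is closer to the one in \cite{GR}: its leaves carry signals, and each node collects the signals of its subtree.

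\begin{theorem}
\label{thm:long}
Consider a perfect scheme with $r=n$ and $\ell\le cF$, where $c\ge2$. For every integer $d\ge2$,
\[
\frac kF\ge\frac1{2n}\left\lfloor\frac{n}{c^{\,9d\log d}}\right\rfloor^{d}.
\]
In particular, $c=n^{o(1)}$ implies $k/F=n^{\omega(1)}$.
\end{theorem}

Let $w=\lfloor n/c^{\,9d\log d}\rfloor$; we may assume $w\ge1$. Put $J=\lceil5d\ln c\rceil$ and $N=wd^J$. For a set $S$ of remaining users let $U_S=(W,X_{[n]\setminus S})$. Since $W$ is independent of $Z$, we have $I(U_S;Z)\le cF$. If $\emptyset\ne T\subseteq S$ and $Q\cap S=\emptyset$, then decoding and secrecy give
\begin{equation}
I(U_S;Z_T|Z_Q)\ge I(W;Z_T|X_{[n]\setminus S},Z_Q)=F. \label{eq:signal}
\end{equation}
Choose uniformly a set $S$ of size $d^J$, a subset $T\subseteq S$ of size $t$, and a subset $Q\subseteq[n]\setminus S$ of size $q$. Define
\[
f(t,q)=\frac1F\,\Ex\,I(U_S;Z_T,Z_Q),
\]
where the expectation is over the three sets. This function takes values in $[0,c]$ and is nondecreasing in each argument. Appendix \ref{app:scale} finds a place where it is nearly flat.

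\begin{lemma}
\label{lem:scale}
There are integers $1\le a\le d^{J-1}$ and $0\le q\le n-2N$ such that $h=f(a,q)-f(0,q)$ satisfies
\[
h\ge1,\qquad f(a,q)-f(0,q+N)\ge\frac{7h}{8},\qquad f(da,q+N)-f(a,q)\le\frac{3h}{8d}.
\]
\end{lemma}

\begin{IEEEproof}[Proof of Theorem \ref{thm:long}]
Choose uniformly at random a family of disjoint sets, consisting of a set $Q$ of size $q$ and sets $G_{i,b}$ of size $d^{J-1}$ for $i\in[d]$ and $b\in[w]$. These contain $q+N\le n$ users in all. Choose also uniform subsets $P_{i,b}\subseteq G_{i,b}$ of size $a$, and let $V=Q\cup\bigcup_{i,b}P_{i,b}$. Information quantities below are evaluated with these sets fixed.

Consider the $w$-ary tree of depth $d$. To a leaf $\lambda=(b_1,\dots,b_d)$ attach the set $S(\lambda)=\bigcup_iG_{i,b_i}$. Given $Z_V$, draw variables $U_\lambda$ independently for all leaves, each from the conditional distribution of $U_{S(\lambda)}$ given $Z_V$. For a node $v=(b_1,\dots,b_i)$, let $U_v$ be the tuple of the $U_\lambda$ at the leaves of its subtree, and set
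\[
R(v)=Q\cup\bigcup_{m\le i}\ \bigcup_{b<b_m}P_{m,b},\qquad \Phi(v)=I(U_v;Z_V|Z_{R(v)}).
\]
If $i\ge1$, also set $P(v)=P_{i,b_i}$.

Let $v'$ range over the children of an internal node $v$. Then
\begin{align*}
\Phi(v)&\stackrel{(a)}{\ge}\sum_{v'}I(U_{v'};Z_{P(v')}|Z_{R(v')})\\
&=\sum_{v'}\Big(\Phi(v')-I(U_{v'};Z_V|Z_{R(v')\cup P(v')})\Big)\\
&\stackrel{(b)}{\ge}\sum_{v'}\Big(\Phi(v')-\sum_{\lambda\text{ in the subtree of }v'}I(U_\lambda;Z_V|Z_{Q\cup P(v')})\Big).
\end{align*}
For (a), apply the chain rule to the blocks of the children in order, and note that $U_{v'}$ is part of $U_v$. For (b), the mutual information is subadditive over the leaves because the $U_\lambda$ are independent given $Z_V$. We also used that $I(U_\lambda;Z_V|Z_B)=I(U_\lambda;Z_V)-I(U_\lambda;Z_B)$ is nonincreasing in $B\subseteq V$.

Now take expectations over the sets. The set $V$ has $da$ users in $S(\lambda)$ and at most $q+N$ users outside it. By symmetry and Lemma \ref{lem:scale}, each subtracted term has mean at most
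\[
F\big(f(da,q+N)-f(a,q)\big)\le\frac{3hF}{8d}.
\]
The set $R(\lambda)$ avoids $S(\lambda)$ and has at most $q+N$ users. Hence
\[
\Ex\,\Phi(\lambda)=\Ex\,I(U_\lambda;Z_V)-\Ex\,I(U_\lambda;Z_{R(\lambda)})\ge F\big(f(a,q)-f(0,q+N)\big)\ge\frac{7hF}{8}.
\]
When we expand $\Phi$ from the root to the leaves, each leaf occurs in $d$ subtracted terms. Therefore
\[
nk\ge H(Z)\ge\Ex\,\Phi(\text{root})\ge w^d\left(\frac78-\frac38\right)hF\ge\frac{w^dF}{2}.
\]
If $c=n^{o(1)}$, this gives $k/F\ge n^{d-1-o(1)}$ for every fixed $d$.
\end{IEEEproof}

\subsection{Linear schemes}
A scheme is linear over a finite field if the keys are linear functions of a uniform random vector, and each signal is a linear function of that vector and the message. In this subsection $F$, $\ell$ and $k$ are measured in field symbols. For such schemes the shared part of the keys can be extracted as a subspace, and a direct argument gives the right exponent. The proof is in Appendix \ref{app:linear}.

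\begin{theorem}
\label{thm:linear}
A perfect linear scheme with $r=n$ and $\ell\le cF$ has
\[
\frac kF\ge\frac{2^{n/(4c)}}{64\,cn}.
\]
\end{theorem}
For integer $c$, the grouping construction is linear and has $k/F\le2^{\lceil n/c\rceil-1}$. Thus for $c=o(n/\log n)$ the optimal value of $k/F$ among linear schemes is $2^{\Theta(n/c)}$.

\subsection{Schemes that use an ideal hash function}
Suppose that the encoders and decoders may query a random oracle that is independent of the keys and of the server's private data. Suppose also that (\ref{eq:secret}) is required only of attackers that make no more queries than a decoder, with no other limit on their computation. Then Theorem \ref{thm:main} still holds. The labels do not involve the oracle, and Lemma \ref{lem:drift} holds for each fixed oracle. The attack in Claim \ref{clm:forge} queries the oracle only in one run of a decoder, and appending the independent oracle does not change the total variation distance in that proof. This argument does not cover schemes that derive the stored keys from the oracle.

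\section{Comparison with Existing Results}
\label{sec:comparison}
\subsection{Comparison with the bounds of \cite{BlundoCresti,KYDB}}
For perfect schemes with $\ell=F$ and $r=n$, these works give the exact key size $2^{n-1}F$, which is stronger than our bounds. In that case the scheme amounts to a distribution of common pads, as in Example \ref{ex:three}. Theorem \ref{thm:main} remains superpolynomial for all $\ell=o(n/\log^2n)$ and tolerates errors. Theorem \ref{thm:long} remains superpolynomial for $\ell=n^{o(1)}F$.

\subsection{Comparison with the combinatorial bounds of \cite{LubyStaddon,GRW}}
A subset-cover scheme with independent keys and $t$ transmissions needs about $\binom nr^{1/t}$ keys, up to factors polynomial in $n$. Within that model this is sharper than Theorem \ref{thm:main}, whose exponent carries a square root. Our results show that, for arbitrary revoked sets and keys of polynomial size, leaving the model saves at most a factor $O(\log n)$ in the cost of sending one bit. For linear schemes it saves at most a constant factor, at every message length.

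\subsection{Comparison with conditional disclosure of secrets}
Without collusion, keys and signals of $n^{o(1)}$ bits are achievable \cite{LVW}. With collusion, a signal of that length requires keys of $2^{n^{1/2-o(1)}}$ bits, by Theorem \ref{thm:main}. Hence the savings of nonlinear disclosure protocols cannot be retained against arbitrary coalitions with keys of polynomial size.

\section{Conclusions and Future Work}
\label{sec:conclusions}
Unconditionally secure broadcast encryption with keys of polynomial size needs a signal of nearly linear length, whatever the code. The proof divides the entropy of one key among the leaves of a tree, and shows that a leaf with too small a share would let the revoked users forge a working key.

Three questions remain. We do not know whether the exponent $\sqrt{n/\ell}$ can be raised to $n/\ell$ for nonlinear schemes, which would remove the last logarithmic factor in Theorem \ref{thm:gap}. For nonlinear schemes with very long messages our bound is superpolynomial but not exponential. Finally, it would be useful to allow keys derived from a random oracle, as in the subset difference scheme of \cite{NNL}. Such an extension would limit black-box constructions from one-way functions.

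\appendices
\section{Proof of Lemma \ref{lem:drift}}
\label{app:drift}
Condition on the revoked blocks, that is, on the $P_i$ with $b_i=0$. This fixes $R_0,\dots,R_d$, and hence the decoders and the functions $\sigma_u$. The blocks $P_i$ with $i\in T=\{i:b_i=1\}$ remain independent and uniform.

Let $K_i(z,z')$ be the transition probability from $Z^{i-1}=z$ to $Z^i=z'$. For $i\notin T$ it is the identity kernel. For $i\in T$ it depends only on $P_i$. With $A=R_{i-1}\cup P_i$ and $p_A$ the distribution of $Z_A$, it satisfies
\[
p(z)K_i(z,z')=\frac{p(z)\,p(z')\,\mathbf 1[z_A=z'_A]}{p_A(z_A)}=p(z')K_i(z',z)
\]
on the support of $p$. So the joint law of the remaining blocks and the key vectors can be written in two ways:
\[
n^{-a|T|}\,p(z^0)\prod_{i=1}^dK_i(z^{i-1},z^i)=n^{-a|T|}\,p(z^d)\prod_{i=1}^dK_i(z^i,z^{i-1}).
\]
The first form generates the process forward from $Z^0$, and the second generates it backward from $Z^d$. In each, the block $P_i$ can be drawn just before the $i$-th transition. For $i\in T$ it follows that
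\begin{itemize}
\item[(F)] $P_i$ is independent of the tuple formed by $Z^0,\dots,Z^{i-1}$ and the blocks $P_m$ with $m<i$;
\item[(B)] $P_i$ is independent of the tuple formed by $Z^i,\dots,Z^d$ and the blocks $P_m$ with $m>i$.
\end{itemize}

For $u=(x,w)$, let $\hat\sigma_{u,i}(z)$ be the fraction of the $a$ entries $j$ of $P_i$ for which $\mu_{j,R}(z_j,x)=w$. A refresh keeps the keys of $P_i$, so $\hat\sigma_{u,i}(Z^{i-1})=\hat\sigma_{u,i}(Z^i)$ for $i\in T$. The other steps do not change the keys. Telescoping gives $\sigma_u(Z^d)-\sigma_u(Z^0)=M_u+M_u'$, where
\[
M_u=\sum_{i\in T}\big(\hat\sigma_{u,i}(Z^{i-1})-\sigma_u(Z^{i-1})\big),\qquad
M_u'=\sum_{i\in T}\big(\sigma_u(Z^i)-\hat\sigma_{u,i}(Z^i)\big).
\]

For fixed $z$, the variable $\hat\sigma_{u,i}(z)$ is the average of $a$ independent bits of mean $\sigma_u(z)$. By Hoeffding's lemma, for every real $\eta$,
\[
\Ex\exp\big(\eta(\hat\sigma_{u,i}(z)-\sigma_u(z))\big)\le\exp\big(\eta^2/(8a)\big).
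\]
By (F), this bound holds for each term of $M_u$ conditionally on all earlier terms. By (B), it holds for each term of $M'_u$ conditionally on all later terms. Hence $\Ex\,e^{\eta M_u}$ and $\Ex\,e^{\eta M_u'}$ are both at most $\exp(\eta^2d/(8a))$. For $\eta>0$, Jensen's inequality yields
\[
\Ex\max_uM_u\le\frac1\eta\ln\sum_u\Ex\,e^{\eta M_u}\le\frac{(\ell+1)\ln2}{\eta}+\frac{\eta d}{8a}.
\]
The best choice of $\eta$ makes the right side $\sqrt{d(\ell+1)\ln2/(2a)}$. The same bound holds for $M'_u$. Adding the two bounds and averaging over the revoked blocks proves the lemma. \hfill\IEEEQED

\section{Proof of Lemma \ref{lem:scale}}
\label{app:scale}
Let $m=\lceil8d(J+2)c\rceil$. We first check that there are enough users. Using $J\le5d\ln c+1$, $\ln c\le c/e$ and $dc\ge4$, we get
\[
m+1\le40d^2c\ln c+24dc+2\le21d^2c^2 .
\]
Also $d^J\le d\,c^{5d\ln d}$. Since $c\ge2$ and $d\ge2$,
\[
(m+1)d^J\le21d^3c^{\,2+5d\ln d}\le c^{\,6.4+3\log d+3.5\,d\log d}\le c^{\,9d\log d}.
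\]
Therefore $(m+1)N\le n$. In particular $f(t,q)$ is defined for all $q\le mN$.

Let $\mathcal T=\{0,1,d,d^2,\dots,d^J\}$. The sum $\sum_{t\in\mathcal T}f(t,q)$ is nondecreasing in $q$ and lies in $[0,(J+2)c]$. So for some $q\in\{0,N,\dots,(m-1)N\}$,
\begin{equation}
f(t,q+N)-f(t,q)\le\frac{(J+2)c}{m}\le\frac1{8d}\qquad\text{for all }t\in\mathcal T. \label{eq:flat}
\end{equation}
This $q$ is at most $n-2N$. By (\ref{eq:signal}), the function $g(t)=f(t,q)-f(0,q)$ lies in $[1,c]$ for $t\ge1$. As $\ln(1+\frac1{4d})>\frac1{5d}$, we have $(1+\frac1{4d})^J>c$. Hence some $a\in\{1,d,\dots,d^{J-1}\}$ has $g(da)\le(1+\frac1{4d})g(a)$. With $h=g(a)\ge1$, inequality (\ref{eq:flat}) gives
\[
f(a,q)-f(0,q+N)\ge h-\frac1{8d}\ge\frac{7h}8,\qquad
f(da,q+N)-f(a,q)\le\frac1{8d}+\frac h{4d}\le\frac{3h}{8d},
\]
as required. \hfill\IEEEQED

\section{Proof of Theorem \ref{thm:linear}}
\label{app:linear}
Identify each linear random variable with the span of its coordinate functionals. Let $V_j$ be the space of $Z_j$, let $V_R=\sum_{j\in R}V_j$, and let $\mathcal W$ be the space of the message. Write $\dim(E|D)=\dim(E+D)-\dim D$. Note that $c\ge1$.

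Fix $S$ with $|S|\ge n/2$. Let $R=[n]\setminus S$, and let $\mathcal X$ be the space of $X_R$. Decoding means $\mathcal W\subseteq\mathcal X+V_j$ for $j\in S$, and secrecy means $\mathcal W\cap(\mathcal X+V_R)=0$. For $j\in S$, write a basis of $\mathcal W$ as $w_i=x_i+y_i$ with $x_i\in\mathcal X$ and $y_i\in V_j$, and let $A_j$ be the span of the $y_i$. By secrecy, no nontrivial combination of the $y_i$ lies in $V_R$. Thus $\dim A_j=F$ and $A_j\cap V_R=0$. The space $A=\sum_{j\in S}A_j$ lies in $\mathcal X+\mathcal W$ and meets $\mathcal W$ trivially, so $\dim A\le cF$.

We pass to a densest subspace and sample from it, a standard device for matroids (compare \cite{Karger}). Let $E_S\subseteq A$ be a subspace that maximizes
\[
\psi(E)=\frac1{|S|}\sum_{j\in S}\dim(A_j\cap E)-\frac{\dim E}{2c}.
\]
Since $\psi(E_S)\ge\psi(A)\ge F/2$, some $A_j\cap E_S$ has dimension at least $F/2$. Hence
\begin{equation}
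\dim(E_S|V_R)\ge F/2. \label{eq:hidden}
\end{equation}
For each subspace $D\subseteq E_S$, the inequality $\psi(D)\le\psi(E_S)$ reads
\[
\frac1{|S|}\sum_{j\in S}\dim(A_j\cap E_S\,|\,D)\ge\frac{\dim(E_S|D)}{2c}.
\]
Start from $D=0$, and repeatedly add $A_j\cap E_S$ to $D$ for a uniform $j\in S$. Each step multiplies the mean of $\dim(E_S|D)$ by at most $1-\frac1{2c}$. If the number of steps is Poisson with mean $|S|\ln2$, the users drawn form a uniformly random subset of $S$. So a uniformly random set $R'\subseteq[n]$ satisfies
\begin{equation}
\Ex\dim(E_S|V_{R'})\le cF\,2^{-|S|/(2c)}\le cF\,2^{-n/(4c)}. \label{eq:known}
\end{equation}

Put $E_S=0$ when $|S|<n/2$. Let $m=\lceil2^{n/(4c)}/(8c)\rceil$, and draw independent uniform subsets $S_1,\dots,S_m$ of $[n]$, with complements $R_1,\dots,R_m$. For each $i$,
\[
\dim\Big(E_{S_i}\,\Big|\,\sum_{t<i}E_{S_t}\Big)\ge\dim(E_{S_i}|V_{R_i})-\sum_{t<i}\dim(E_{S_t}|V_{R_i}).
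\]
We have $|S_i|\ge n/2$ with probability at least $1/2$. By (\ref{eq:hidden}) and (\ref{eq:known}), the right side has mean at least $F/4-(m-1)cF\,2^{-n/(4c)}\ge F/8$. All the spaces $E_{S_i}$ lie in $V_{[n]}$, so summing over $i$ gives
\[
nk\ge\dim V_{[n]}\ge\frac{mF}{8}\ge\frac{F\,2^{n/(4c)}}{64c},
\]
which is the stated bound. \hfill\IEEEQED

\end{document}
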